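\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Rat{{\rm Rat}_d}
\def\Crit{{\mathcal C}}
\def\ddc{{\rm dd}^{\rm c}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{A criterion for dynamical currents to be pluripolar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a dominant rational map of $\P^k$ of degree $d\geq2$. Let $\lambda_F(r)$ be the infimum of the first dynamical degree over the maps at distance less than $r$ from a lift $F$ of $f$. We prove that
\begin{itemize}
\item if $\int_0 (d-\lambda_F(r))\frac{dr}{r|\log r|}$ diverges, the Green current of $f$ is carried by a pluripolar set and is the only invariant current of mass $1$;
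\item if this integral converges, the Green current gives no mass to pluripolar sets.
\end{itemize}
This replaces a Baire category theorem of Buff by a necessary and sufficient condition. The second case holds for every algebraically stable map with algebraic coefficients.
\end{abstract}

\maketitle

Throughout, $k\geq2$ and $d\geq 2$ are integers and $\omega$ is the Fubini--Study form of $\P^k$, of mass $1$. By a \emph{current} we mean a positive closed $(1,1)$-current on $\P^k$. A current of mass $1$ can be written $\omega+\ddc u$ with $u$ an $\omega$-psh function. Its trace is the probability measure
\[\mu_u=(\omega+\ddc u)\wedge\omega^{k-1}.\]
The current is \emph{pluripolar} if its trace is carried by a pluripolar set.

Let $\Rat$ be the set of maps $F:\C^{k+1}\to\C^{k+1}$ whose coordinates are homogeneous polynomials of degree $d$ without common factor, and whose Jacobian $J_F$ is not identically zero. It is open in a finite-dimensional vector space, on which we fix a norm. We write $f$, $h$ for the rational maps of $\P^k$ induced by $F$, $H$, and exponents denote iterates. The first dynamical degree is
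\[\lambda(f)=\lim_n\,(\deg f^n)^{1/n}=\inf_n\,(\deg f^n)^{1/n}.\]
The map $f$ is \emph{(algebraically) stable} if $\deg f^n=d^n$ for all $n$, that is, if $\lambda(f)=d$. Stable or not, it has a Green current $T_f=\lim d^{-n}(f^*)^n\omega$, which satisfies $f^*T_f=d\,T_f$ (Sibony \cite{S}).

Sibony proved that $T_f$ is pluripolar when $f$ is unstable. Buff \cite{Bu} discovered that this can also happen for stable maps. He considers a continuous family $(F_t)_{t\in[0,1]}$ with a continuously varying nonzero fixed point, whose unstable parameters form a countable dense set. He shows that for Baire generic $t$ the Green current is pluripolar, and is the only invariant current of mass $1$. His argument does not say which parameters have this property, nor whether closeness to unstable maps is its only possible cause. We answer both questions. Set
\[\lambda_F(r)=\inf\{\lambda(h)\ :\ H\in\Rat,\ \|H-F\|<r\}.\]

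\begin{theorem}
Let $F\in\Rat$ and consider the series
\begin{equation}\label{series}
\sum_{j\geq1}\bigl(d-\lambda_F(e^{-2^j})\bigr).
\end{equation}
\begin{itemize}
\item If it diverges, $T_f$ is pluripolar. Moreover $d^{-n}(f^*)^nS\to T_f$ exponentially fast, uniformly over all currents $S$ of mass $1$. In particular $T_f$ is the only current of mass $1$ with $f^*T=d\,T$.
\item If it converges, $T_f$ gives no mass to any pluripolar set.
\end{itemize}
\end{theorem}

Since $\lambda_F$ is monotone, \eqref{series} converges if and only if the integral in the abstract does. The first corollary contains Buff's theorem and needs no fixed point.

\begin{corollary}\label{cor1}
In any continuous family $(F_t)$ in $\Rat$, the parameters for which $T_{f_t}$ is pluripolar form a $G_\delta$ set containing all the unstable parameters.
\end{corollary}

\begin{corollary}\label{cor2}
There is $\vartheta=\vartheta(k,d)<1$ with the following property. Let $f$ be stable, let $\rho_n$ be the distance from $F$ to $\{H\in\Rat:\deg h^n<d^n\}$, and put $\ell_n=\log^+\log^+(1/\rho_n)$. Then
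\[\sum d^{-n}\ell_n=\infty\ \Longrightarrow\ T_f\text{ is pluripolar}\ \Longrightarrow\ \sum\vartheta^n\ell_n=\infty.\]
If $f$ is stable and $F$ has algebraic coefficients, $T_f$ gives no mass to pluripolar sets.
\end{corollary}

For an example, take the quadratic family $(f_t)$ of Diller and Guedj \cite{DG}, a variant of an example of Favre \cite{Fa}, parametrized as in \cite{Bu}. It is stable for irrational $t$. For $t=(2p+1)/2q$, the degree has dropped by the iterate $q+2$. So the Green current is pluripolar for every irrational $t$ that lies within $\exp(-\exp 2^q)$ of such a fraction for infinitely many $q$.

The known conditions that rule out a pluripolar Green current are mostly energy conditions. They go back to Bedford and Diller \cite{BD}, and were weakened by Diller, Dujardin and Guedj \cite{DDG} for surface maps of small topological degree. The alternative of Lemma \ref{zeroone} below appears in \cite{DDG} for those maps. Energy conditions have been checked over number fields for birational surface maps by Jonsson and Reschke \cite{JR}, and for a class of birational maps of $\P^k$ by Gauthier and Vigny \cite{GV}. Xie \cite{X} proved that dynamical degrees are lower semicontinuous in families. The theorem says that pluripolarity of $T_f$ is decided by the modulus of this semicontinuity at $F$.

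The proof borrows two further ideas. The first is that volume estimates are governed by multiplicities of the Jacobian, whose maximal growth is confined to invariant subvarieties; see Favre and Jonsson \cite{FJ}, Guedj \cite{Gu} and Parra \cite{Pa}. The second is that two nested singularity types of nearly equal Monge--Amp\`ere mass are close. It comes from Darvas, Di~Nezza and Lu \cite{DDL}, and we prove the algebraic form that we need in Lemma \ref{psef}.

\section{Dynamical Green currents}

The letters $c$, $C$ denote positive constants that may change from line to line. Rescaling $F$ does not affect the convergence of \eqref{series}, so we assume $\|F(z)\|\leq\frac12\|z\|^d$. On $\P^k$ we define
\[\gamma=\tfrac1d\log\|F(z)\|-\log\|z\|\leq0,\qquad \Lambda u=\gamma+\tfrac1d\,u\circ f,\qquad g_n=\sum_{i<n}d^{-i}\gamma\circ f^i.\]
The operator $\Lambda$ is the action of $d^{-1}f^*$ on potentials, and $\Lambda^nu=g_n+d^{-n}u\circ f^n$. The sequence $g_n$ decreases to an $\omega$-psh function $g$, with $\Lambda g=g$ and $T_f=\omega+\ddc g$. We put $\mu=\mu_g$.

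An $\omega$-psh function is \emph{normalized} if its supremum is $0$. We write $\Crit=\{J_F=0\}$, and $u_J$ for the normalized potential of the divisor of $J_F$ divided by its degree. We use the following known facts.
\begin{itemize}
\item[(F1)] Every current of mass $1$ with $f^*T=d\,T$ has a potential $\leq g$. If $f$ is unstable, $T_f$ is pluripolar (\cite{S}; see \cite[\S1 and Proposition 1]{Bu}).
\item[(F2)] If $u\leq v$ are $\omega$-psh and $\mu_v$ is carried by $\{v=-\infty\}$, then $u-v$ is constant \cite[Lemme 1]{Bu}.
\item[(F3)] The current ${\bf 1}_{\{u>-\infty\}}(\omega+\ddc u)$ is closed and gives no mass to pluripolar sets \cite{BEGZ}.
\item[(F4)] Normalized $\omega$-psh functions form a compact subset of $L^1$ and satisfy Skoda's estimate $\vol\{u<-t\}\leq Ce^{-ct}$. By desingularization, the same holds on an irreducible subvariety $Y$, with the normalization $\sup_Yu=0$.
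\end{itemize}

\begin{lemma}\label{zeroone}
Either $T_f$ is pluripolar, or it gives no mass to pluripolar sets.
\end{lemma}

\begin{proof}
Write $T_f=T'+T''$ with $T''={\bf 1}_{\{g=-\infty\}}T_f$. Since $f$ is a local biholomorphism off $\Crit$, the current $f^*T''$ is pluripolar. It is at most $d\,T_f$, hence at most $d\,T''$ by (F3). Comparing masses, we see that $T''$ is invariant, and so is $T'$.

Suppose that both are nonzero. Then $g=(1-t)u'+tu''$ with $0<t<1$, where $u'$, $u''$ are potentials of their normalizations. By (F1) we have $u'\leq g+C$, hence $u'\leq u''+C$. By (F2) and (F3), $T'$ and $T''$ are proportional, which is absurd.
\end{proof}

Call an irreducible subvariety $Y$ \emph{periodic} if, for some $q\geq1$, the map $F^q$ does not vanish identically on $Y$ and $f^q$ maps $Y$ dominantly to itself. Call $F$ \emph{exceptional} if some periodic $Y$ satisfies
\[\liminf_n d^{-n}\ord_Y J_{F^n}>0.\]

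\begin{lemma}\label{nonexc}
If $T_f$ is pluripolar, in particular if $f$ is unstable, then $F$ is not exceptional.
\end{lemma}

\begin{proof}
Let $Y$ be periodic. Choose an open piece of $Y$ on which $g_q$ is bounded. Its image under $f^q$ contains an open subset of $Y$, so (F4) gives
\[\sup\nolimits_Y\Lambda^qu\geq d^{-q}\sup\nolimits_Yu-C\]
for all $\omega$-psh $u$. Iterating, we find that $g\not\equiv-\infty$ on $Y$.

The case $Y=\P^k$ shows that $(\Lambda^iu_J)$ is relatively compact in $L^1$. Its cluster values are at most $g$, so $\omega+\ddc\Lambda^iu_J\to T_f$ by (F2). As $J_{F^n}=\prod_{i<n}J_F\circ F^i$, the normalized divisors of $J_{F^n}$ also tend to $T_f$. If $Y$ made $F$ exceptional, upper semicontinuity would give $T_f$ a positive Lelong number at every point of $Y$. Then $g\equiv-\infty$ on $Y$, a contradiction.
\end{proof}

\section{Non-exceptional maps}

Let $w$ be a divisorial valuation on $\P^k$ and $A(w)$ its log discrepancy. The function $A$ is homogeneous of degree $1$. It equals $1$ at $\ord_E$ for a prime divisor $E\subset\P^k$, and $k$ at $\ord_x$ for a point $x$. For a homogeneous polynomial $P$, we compute $w(P)$ in an affine chart meeting the centre of $w$. For a tuple of polynomials we take the minimum. The change of variables formula gives
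\begin{equation}\label{push}
\begin{aligned}
f^n_*w(P)&=w(P\circ F^n)-w(F^n)\deg P,\\
A(f^n_*w)&=A(w)+w(J_{F^n})-(k+1)w(F^n).
\end{aligned}
\end{equation}
By Cramer's rule, a regular vector field lifts to a model with a pole of order at most $A(\ord_E)-1$ along a prime divisor $E$ of that model. Hence every first partial derivative satisfies $w(\partial P)\geq w(P)-A(w)$. For $x$ in the centre of $w$, it follows that
\begin{equation}\label{skoda}
w(P)\leq A(w)\ord_xP\leq A(w)\deg P,\qquad A(f^n_*w)\leq(k+1)d^nA(w).
\end{equation}

\begin{proposition}\label{contraction}
There is $N=N(k,d)$ such that $A(f^N_*w)\leq\frac12d^NA(w)$ for every non-exceptional $F\in\Rat$ and every divisorial valuation $w$.
\end{proposition}

\begin{proof}
Suppose that no $N$ works. Fix $n$ and take $N$ much larger. Choose a non-exceptional $F$ and $w$ with $A(w)=1$ such that the valuations $w_i=d^{-i}f^i_*w$ satisfy $A(w_N)>1/2$. By \eqref{skoda}, we have $\frac1{2(k+1)}\leq A(w_i)\leq k+1$ for $i\leq N$. Moreover
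\[d^{-i-n}w(F^{i+n})=d^{-i}w(F^i)+d^{-n}w_i(F^n)\quad\text{and}\quad d^{-N}w(F^N)\leq1.\]
So some $i\leq N-n$ has $w_i(F^n)\leq d^n/\lfloor N/n\rfloor$. Put $v=w_i/A(w_i)$. By \eqref{push},
\[v(J_{F^l})\geq c_0d^l-1\quad(l\leq n),\qquad c_0=\tfrac12(k+1)^{-2}.\]

Let $\mathfrak a$ be the ideal generated by the derivatives of $J_{F^l}$ of order at most $c_0d^l-2$, for $l\leq n$. Then $v\geq1$ on $\mathfrak a$. If $F^n$ vanished on the zero set of $\mathfrak a$, the effective Nullstellensatz would put the $q$-th powers of its coordinates in $\mathfrak a$, with $q=q(n,k,d)$. This would give $v(F^n)\geq1/q$, which is false for large $N$. So there is $x\in\P^k$ with
\[F^n(x)\neq0\quad\text{and}\quad\ord_xJ_{F^l}\geq c_0d^l-2\quad(l\leq n).\]
Now use $J_{F^{i+l}}=(J_{F^l}\circ F^i)J_{F^i}$ and apply \eqref{skoda} to $f^i_*\ord_x$. With $c_1=c_0/(k(k+1))$, we obtain
\[\ord_{f^i(x)}J_{F^l}\geq c_1d^l-1\qquad(i+l\leq n).\]

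The pairs $(H,y)$ with $\ord_yJ_{H^l}\geq c_1d^l-1$ for all $l\geq1$ form a Zariski closed set $\Sigma$. By Noetherianity, the conditions with $l\leq l_0$ define it. For each $n$ we have thus found a non-exceptional $F_n$ and a point whose first $n-l_0$ iterates are defined and lie in the fibre $\Sigma_{F_n}$.

Over an ultrapower of $\C$, these data give a map $\tilde F$ and a point whose whole orbit is defined and lies in $\Sigma_{\tilde F}$. The Zariski closures of the tails of this orbit stabilize to a set $Z$. Each component of $Z$ contains points of the orbit, and $\tilde f$ maps $Z$ densely into itself. So $\tilde f$ permutes the components dominantly, and $\Sigma_{\tilde F}$ contains a periodic subvariety. Once its period and the degrees of its equations are bounded, this is a first-order property. It therefore holds for some $F_n$, which is then exceptional, a contradiction.
\end{proof}

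Put $\theta=(3/4)^{1/N}$, so that $\theta d\geq3/2$. Together with \eqref{skoda}, the proposition gives, for non-exceptional $F$,
\begin{equation}\label{valdecay}
f^m_*w(P)\leq C(\theta d)^mA(w)\deg P,\qquad C=C(k,d).
\end{equation}

\begin{proposition}\label{volume}
Let $F$ be non-exceptional. If $u$ is normalized, $s\geq1$, and $\rho\leq e^s\omega^k$ is a probability measure, then
\[\int|u\circ f^m|\,d\rho\leq C(\theta d)^ms\qquad(m\geq0).\]
\end{proposition}

\begin{proof}
Let $\mathcal J$ be the real Jacobian of $f^N$ for the Fubini--Study metric, and put $b=\frac34d^N-1$. Proposition \ref{contraction} says that $w(J_{F^N})-(k+1)w(F^N)<bA(w)$ for all $w$. Computing on a log resolution, we see that $\mathcal J^{-1/b}$ is integrable. H\"older's inequality then gives
\[\vol f^{-N}(X)\leq C(\vol X)^{1/(1+b)}\]
for Borel sets $X$. By \eqref{skoda}, the same holds for $f$ itself with $b=(k+1)d$. Iterating and using (F4), we get $\vol\{|u\circ f^m|>t\}\leq C\exp(-ct(\theta d)^{-m})$. It remains to integrate $\min(1,e^s\vol\{|u\circ f^m|>t\})$ over $t>0$.
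\end{proof}

\section{The algebraically unstable case}

For $H\in\Rat$, set $\delta_n(H)=d^{-n}\deg h^n$ and $\eta(H)=1-\lambda(h)/d$. We also write $\eta_F(r)=1-\lambda_F(r)/d$. In this section all constants depend only on $k$ and $d$.

\begin{proposition}\label{unstable}
For every $H\in\Rat$ and $n\geq1$:
\begin{itemize}
\item[(a)] $d^{-n}\ord_WH^n\leq C\eta(H)$ for each component $W$ of $\{J_H=0\}$;
\item[(b)] $1-\delta_{3n}(H)\geq c\min(1,n\eta(H))-Cn\theta^{n/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $\eta>0$. Then $H$ is not exceptional, by Lemma \ref{nonexc}. For a prime divisor $E\subset\P^k$, put $\kappa_n(E)=d^{-n}\ord_EH^n$ and $w_E^n=d^{-n}h^n_*\ord_E$. By \eqref{push} and \eqref{valdecay},
\begin{equation}\label{kappa}
\kappa_{m+n}(E)=\kappa_m(E)+d^{-n}w_E^m(H^n),\qquad w_E^m(P)\leq C\theta^m\deg P.
\end{equation}
In particular $0\leq\kappa_{m+1}-\kappa_m\leq C\theta^m$. Let $W$, $W'$ range over the components of $\{J_H=0\}$, identified with their equations. Put $\bar\kappa_n=\max_W\kappa_n(W)$.

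Given $E$, let $i\leq\infty$ be the first time at which $J_H\circ H^i$ vanishes on $E$. For $n\leq i$, the map $h^n$ is a local biholomorphism at the generic point of $E$. So $\kappa_n(E)=0$, and $h^n_*\ord_E$ is the order along a prime divisor, which is one of the $W$ exactly when $n=i$. Let $d^ib_{i,W}$ be the total degree of the divisors $E$ that reach $W$ in this way at time $i$.

We count the degree of the common factor of $H^n$, and the degree of the pull-back of $W'$ by the reduced lift of $h^n$. This gives
\begin{align}
1-\delta_n&=\sum_W\sum_{i<n}b_{i,W}\,\kappa_{n-i}(W),\label{count1}\\
\delta_n\deg W'&=\sum_W\sum_{i\leq n}b_{i,W}\,w_W^{n-i}(W').\label{count2}
\end{align}
The second identity implies $b_{n,W}\leq C\delta_n$. We claim that
\begin{equation}\label{repeat}
1-\delta_{3n}\geq c\min(1,n\bar\kappa_n).
\end{equation}
This is clear if $\delta_n<1/2$. It is also clear for bounded $n$, since $1-\delta_n\geq\bar\kappa_n$. Otherwise, choose $W'$ with $\kappa_n(W')=\bar\kappa_n$ and put $B_W=\sum_{i<n}b_{i,W}\leq Cn$. Summing \eqref{count2} over the times less than $n$ gives
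\[n/2\leq\sum_WB_W\sum_{m\geq0}w_W^m(W').\]
For a suitable constant $m_0$, the terms with $m>m_0$ contribute at most $n/4$. So $B_Ww_W^m(W')\geq cn$ for some $W$ and some $m\leq m_0\leq n$. By \eqref{kappa}, we have $\kappa_{m+n}(W)\geq\bar\kappa_nw_W^m(W')$. Now \eqref{count1} gives $1-\delta_{3n}\geq B_W\kappa_{m+n}(W)\geq cn\bar\kappa_n$, which proves the claim.

For (a), we may assume that $\eta$ is small, as $\kappa_n\leq1$. We have $\delta_{3n}\geq(1-\eta)^{3n}$, so \eqref{repeat} gives $3n\eta\geq c\min(1,n\bar\kappa_n)$. With $n=\lfloor c/(4\eta)\rfloor$, this forces $\bar\kappa_n\leq C\eta$. Hence $\sup_m\bar\kappa_m\leq C\eta+C\theta^n\leq C\eta$.

For (b), take $z=1+c\min(\eta,1/n)$, with $c<1$ so small that $z\leq\theta^{-1/2}$. Since $z(1-\eta)<1$, the sum $D=\sum\delta_iz^i$ is finite. By \eqref{count1} and the bound $b_{i,W}\leq C\delta_i$,
\[1+(z-1)D=\sum_i(\delta_i-\delta_{i+1})z^{i+1}\leq CD\sum_W\sum_m(\kappa_{m+1}-\kappa_m)(W)\,z^m.\]
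Divide by $D$ and split the last sum at $m=n$. We obtain $\min(\eta,1/n)\leq C\bar\kappa_n+C\theta^{n/2}$, and (b) follows from \eqref{repeat}.
\end{proof}

\section{Existence of pluripolar currents}

\begin{proposition}\label{diverge}
If \eqref{series} diverges, then $\mu$ is carried by $\{g=-\infty\}$.
\end{proposition}

\begin{proof}
The numbers $\eta_j=\eta_F(e^{-2^j})$ are non-increasing. By Cauchy's condensation test, $\sum_l\min(1,2^l\eta_{q2^l})=\infty$ for every integer $q\geq1$. Take $q$ large and apply Proposition \ref{unstable}(b) with $n=2^l$. For each large $m$ of the form $3\cdot2^l$, we get $H_m\in\Rat$ such that
\[\|H_m-F\|\leq\exp(-d^{3m})\quad\text{and}\quad\sum_m\bigl(1-\delta_m(H_m)\bigr)=\infty.\]

Fix $M>0$, and for $\omega$-psh $u$ put $I(u)=\int(u+M)^+d\mu_u$. We will show that for these $m$, when large,
\begin{equation}\label{loss}
I(g_{2m})\leq\delta_m(H_m)\,I(g_m)+\int(g_m-g_{2m})\,\omega^k+\frac Cm.
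\end{equation}
The last two terms are summable over $m=3\cdot2^l$, so \eqref{loss} implies $I(g_m)\to0$ along this sequence. The function $\varphi=(u+M)^+$ is bounded and $\omega$-psh, and $I(u)=\int\varphi\,d\mu_\varphi$ because $\mu_u=\mu_\varphi$ on $\{u>-M\}$. Hence $I$ is continuous along decreasing sequences, by the Bedford--Taylor theorem. So $I(g)=0$ for every $M$, as required.

To prove \eqref{loss} we use Stokes' formula: for $\varphi$ bounded and $\varphi,u,u'$ all $\omega$-psh,
\begin{equation}\label{stokes}
\int\varphi\,(d\mu_u-d\mu_{u'})=\int(u-u')(d\mu_\varphi-\omega^k).
\end{equation}
Write $H=H_m$ and $\delta=\delta_m(H)$. Let $g_m^H\leq0$ be the analogue of $g_m$ for $H$, and put $v=\Lambda^m(g^H_m)\leq g_m$. On the unit sphere, $\|H^m-F^m\|\leq C^m\exp(-d^{3m})$. So $\max(g_m^H,-md^m)$ and $\max(g_m,-md^m)$ differ by at most $1$. Since $g_{2m}=\Lambda^mg_m$, it follows that
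\[|\max(v,-m)-\max(g_{2m},-m)|\leq d^{-m}.\]
By \eqref{stokes}, this gives $|I(v)-I(g_{2m})|\leq3d^{-m}$ when $m\geq M$. It also shows that $\sup v\geq-C$. Hence $\int(-m-v)^+\omega^k\leq C/m$ by (F4), and
\begin{equation}\label{l1}
\int(g_m-v)\,\omega^k\leq\int(g_m-g_{2m})\,\omega^k+\frac Cm.
\end{equation}

Splitting off the common factor of $H^m$, write $g_m^H=(1-\delta)u'+\delta u''$. Here $u'$ and $u''$ are $\omega$-psh, $u''$ is normalized, and $\omega+\ddc u'$ is a multiple of a divisor. As $g_m^H\leq0$, integration and (F4) give $(1-\delta)u'\leq C$. With $v'=\Lambda^mu'$ and $v''=\Lambda^mu''$, we have
\[v=(1-\delta)v'+\delta v'',\qquad 0\leq\delta(g_m-v'')\leq g_m-v+Cd^{-m}.\]
The measure $(1-\delta)\mu_{v'}$ is carried by a hypersurface on which $v=-\infty$. So, with $\varphi=(g_m+M)^+$, formula \eqref{stokes} yields
\[I(v)\leq\delta\int\varphi\,d\mu_{v''}\leq\delta I(g_m)+\delta\int(g_m-v'')\,\omega^k.\]
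Together with \eqref{l1}, this proves \eqref{loss}.
\end{proof}

\section{Two technical lemmas}

The first lemma bounds the singularities of all the terms of the series defining $g$ by those of a single function. We have no control on the constants $C_m$, and will need none.

\begin{lemma}\label{psef}
There are $\theta_1<1$, constants $C_m$ and an $\omega$-psh function $u'\leq0$ such that $u_*=\frac12(u_J+u')$ satisfies
\[d^{-m}|\gamma\circ f^m|\leq C\theta_1^m|u_*|+C_m\qquad(m\geq0).\]
\end{lemma}

\begin{proof}
Let $X\to\P^k$ be a smooth modification that principalizes the base ideals of $F^m$ and $F^{m+1}$. For $i=0,m,m+1$, let $L_i$ be the pull-back of $\mathcal O(1)$ to $X$ by $f^i$. Put
\[D_p(m)=d^{-pm}L_m^p\cdot L_0^{k-p}\qquad(0\leq p\leq k).\]
These normalized degrees of $f^m$ are at most $1$ and submultiplicative in $m$ \cite{RS}. So each $D_p$ is identically $1$ or decays exponentially. In both cases $|D_p(m)-D_p(m+1)|\leq C\theta_0^m$ for some $\theta_0<1$.

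On $X$, the function $d\cdot\gamma\circ f^m$ has logarithmic poles along an effective divisor $Z$ in the class $dL_m-L_{m+1}$. The line bundles
\[\mathcal A=L_{m+1}+d^{m+1}L_0,\qquad\mathcal B=\mathcal A+Z=dL_m+d^{m+1}L_0\]
are globally generated, and
\[0\leq\mathcal A^{k-1}\cdot Z\leq\mathcal B^k-\mathcal A^k\leq C\theta_0^md^{(m+1)k}\leq C\theta_0^m\mathcal A^k.\]
Let $b=\max(1,\lfloor c\theta_0^{-m/k}\rfloor)$ with $c$ small. For $j\geq n$ we have $n\mathcal B-jZ=j\mathcal A-(j-n)\mathcal B$, so $h^0(Z,n\mathcal B-jZ)\leq h^0(Z,j\mathcal A)$. Restricting successively to $Z$ and using asymptotic Riemann--Roch, we get
\begin{align*}
h^0(X,n\mathcal B-bnZ)&\geq h^0(X,n\mathcal A)-\sum_{n\leq j<bn}h^0(Z,j\mathcal A)\\
&=\frac{n^k}{k!}\bigl(\mathcal A^k-(b^k-1)\mathcal A^{k-1}\cdot Z\bigr)+o(n^k).
\end{align*}
This is positive for large $n$. As $2d^{m+1}L_0-\mathcal B$ is effective, we obtain a homogeneous polynomial of degree $2nd^{m+1}$ whose pull-back vanishes on $bnZ$. The associated normalized $\omega$-psh function $u_m$ satisfies $d^{-m}\gamma\circ f^m\geq(2/b)u_m-C_m$. Take $\theta_1=\theta_0^{1/(2k)}$ and $u'=(1-\theta_1)\sum\theta_1^mu_m$.
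\end{proof}

The second lemma says that if $g$ is very negative around a critical hypersurface, then $F$ is close to an unstable map. Let $g^\sigma(y)$ be the maximum of $g$ on the closed ball of centre $y$ and radius $e^{-\sigma}$. This function is $\omega$-psh, being the maximum of $g\circ\tau$ over the unitary maps $\tau$ that move every point by at most $e^{-\sigma}$. With $W$ ranging over the components of $\Crit$, put
\[\chi(\sigma)=\max_W\,\bigl(-\sup\nolimits_Wg^\sigma\bigr).\]

We need Brownawell's inequality \cite{Br}, in the following weakened form. Consider integer polynomials of degree at most $D\geq2$, with coefficients bounded by $e^D$. If they have no common zero within distance $\rho\leq1$ of a point $\zeta$, then one of them has modulus at least $(\rho/2)^{D^C}$ at $\zeta$. Here $C$ depends only on $\|\zeta\|$ and on the number of variables.

\begin{lemma}\label{loja}
If $F$ is not exceptional, then for large $\sigma$,
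\[\chi(\sigma)\leq\sigma\eps(\sigma),\qquad\text{where }\eps(\sigma)=C\bigl(\eta_F(e^{-\sqrt\sigma})+\sigma^{-c}\bigr).\]
\end{lemma}

\begin{proof}
Let $W$ realize the maximum in $\chi=\chi(\sigma)$. Put $r=e^{-\sigma}$ and $m=\lfloor c_2\log\sigma\rfloor$, with $c_2$ small. For $y\in W$ we have $g\leq-\chi$ on $B(y,r)$. By Proposition \ref{volume}, $\chi\leq C\sigma$, and the mean of $g_m=g-d^{-m}g\circ f^m$ on this ball is at most $-\chi+C\theta^m\sigma$. Since $g_m\leq0$, the submean inequality on balls of radius $2r$ gives
\[g_m\leq-t\sigma\ \text{ on }B(y,r),\qquad t=c\chi/\sigma-C\theta^m-C/\sigma\leq1.\]
It suffices to show that $t<2d^{-m}$ or $t\leq C\eta_F(e^{-\sqrt\sigma})$. So assume $t\geq2d^{-m}$, and let $p=\lceil td^m/2\rceil$. By Cauchy's estimates, the derivatives of order $p-1$ of $F^m$ are at most $\exp(C^m-\sigma)$ at the unit vectors above $W$.

For a variable tuple $H$, list the derivatives of order $p-1$ of the coordinates of $H^m$ as $Q_0,Q_1,\dots$. Let $R(H;\xi,\xi',s)$ be the resultant of the two binary forms obtained by restricting $J_H$ and $\sum s^iQ_i$ to the line $(x_0,x_1)\mapsto x_0\xi+x_1\xi'$. It is an integer polynomial whose degree and logarithmic height are at most $C^m$.

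Every line meets $W$. So for $H=F$ the two forms have an approximate common root, and $|R(F;\cdot)|\leq\exp(C^m-\sigma)$ on the unit polydisc. The coefficients of $R$ with respect to $(\xi,\xi',s)$ are thus polynomials in $H$ bounded by $\exp(C^m-\sigma)$ at $F$. If $c_2$ is small enough, Brownawell's inequality gives them a common zero $H$ with $\|H-F\|<e^{-\sqrt\sigma}$. For large $\sigma$, it belongs to $\Rat$.

On a generic line, one of the finitely many zeros of $J_H$ is then a zero of $\sum s^iQ_i$ for infinitely many $s$, hence of every $Q_i$. By Euler's identity, $H^m$ vanishes to order at least $p$ there. So $\ord_{W'}H^m\geq p$ for some component $W'$ of $\{J_H=0\}$. Proposition \ref{unstable}(a) gives $t\leq C\eta(H)$.
\end{proof}

\section{Orbits of typical points}

\begin{proposition}\label{converge}
If $F$ is not exceptional and \eqref{series} converges, then $g>-\infty$ $\mu$-almost everywhere.
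\end{proposition}

Under these assumptions $f$ is stable. The function $\eps$ of Lemma \ref{loja} is non-increasing, and $\sum\eps(\beta^n)<\infty$ for $\beta=5/4$. We increase $\theta$ so that $\theta_1\leq\theta<1$; note that $\beta<\theta d$.

By Proposition \ref{volume}, the Lelong numbers of $g=g_m+d^{-m}g\circ f^m$ are at most $C\theta^m$ outside $\{F^m=0\}$. As $f$ is stable, $\mu$ gives no mass to hypersurfaces. So we only consider points $x$ whose orbit avoids $\Crit$, in a fixed bounded subset of an affine chart. ``Almost every'' refers to $\mu$.

For a function $U$, let $U[\sigma]$ be its mean on the Euclidean ball $B(x,e^{-\sigma})$. For $\omega$-psh $u$, let $\hat u=u+\frac12\log(1+\|\cdot\|^2)$ be the corresponding psh function on the chart. Then $\hat u[\sigma]$ is convex and non-increasing in $\sigma$. Its slope $\nu_u(\sigma)=-\frac d{d\sigma}\hat u[\sigma]$ satisfies, with $r=e^{-\sigma}\leq 1$,
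\begin{equation}\label{slope}
c\,\mu_u(B(x,r/2))\leq r^{2k-2}\nu_u(\sigma)\leq C\mu_u(B(x,r))\leq Cr^{2k-2}.
\end{equation}

Put $a=1+|u_J|$. Euler's identity gives $|J_F|\leq C\|F\|$ on the unit sphere, so $|\gamma|\leq Ca$. On the ball of radius $e^{-Ca(y)}$ about a point $y$, the map $f$ is therefore bi-Lipschitz and $\gamma$ is Lipschitz, with constants $e^{Ca(y)}$. With $C_1$ large, define
\[\sigma_0=C_1,\qquad\sigma_{n+1}=\beta\sigma_n+C_1a(f^nx).\]
Then $\sigma_n\geq\beta^n$. Composing the local estimates, we find that for large $n$:
\begin{itemize}
\item $f^n$ is $e^{\sigma_n}$-bi-Lipschitz on $B(x,e^{-\sigma_n})$. So for $\sigma\geq\sigma_n$, the image of $B(x,e^{-\sigma})$ contains $B(f^nx,e^{-\sigma-\sigma_n})$;
\item $\hat g_n$ oscillates by at most $d^{-n}$ on $B(x,e^{-\sigma_n})$.
\end{itemize}
For $\sigma\geq\sigma_n$, the image under $f^n$ of the uniform measure on $B(x,e^{-\sigma})$ has density at most $e^{C\sigma}$. By Proposition \ref{volume}, for $u\in\{g,u_J,u_*\}$,
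\begin{equation}\label{mean}
|u\circ f^{n+i}|[\sigma]\leq C(\theta d)^i\sigma\qquad(\sigma\geq\sigma_n,\ i\geq0).
\end{equation}

Let $\tau_n=\max\bigl(\sigma_n,-\log\dist(x,\{J_F\circ F^n=0\})\bigr)$. For $\sigma\geq\tau_n$, the psh function corresponding to $\Lambda^nu_J$ is pluriharmonic on $B(x,e^{-\sigma})$, while $\hat g_n(x)\leq\hat g_n[\sigma]$. Hence
\begin{equation}\label{point}
a(f^nx)\leq1+|u_J\circ f^n|[\sigma]\qquad(\sigma\geq\tau_n).
\end{equation}

Finally, put $v_n=\Lambda^nu_*$. We measure how much more concentrated $\mu_{v_n}$ is than $\mu$ near $x$ by
\[K_n=1+\sup\Bigl\{\frac{\nu_{v_n}(\sigma)}{\nu_g(\sigma/4)+n^{-10}d^{-n}}\ :\ \frac{\sigma_n}n\leq\sigma\leq n^3\sigma_n\Bigr\}.\]
Given a threshold $K\geq2$, let $\xi_n=\log K_n$ if $K_n>K$, and $\xi_n=0$ otherwise. The constants $C$ below do not depend on $K$.

\begin{lemma}\label{rare}
For almost every $x$,
\[K_n\bigl(n^{-2}+\eps(\beta^n)\bigr)\to0\quad\text{and}\quad\limsup_{N\to\infty}\frac1N\sum_{n<N}\xi_n\leq CK^{-1/2}.\]
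\end{lemma}

\begin{lemma}\label{crude}
For almost every $x$ and all large $n$, both $\tau_n$ and $\sigma_{n+1}$ are at most $CK_n\sigma_n$.
\end{lemma}

\begin{lemma}\label{fine}
Let $K$ be large and $m=\lceil(\log K)^6\rceil$. For almost every $x$ and all large $n$, if $K_n,\dots,K_{n+m-1}\leq K$, then $\sigma_{n+m}\leq e^{-1}d^m\sigma_n$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{converge}]
Let $K$ and $m$ be as in Lemma \ref{fine}. For almost every $x$ and large $n$, we claim that
\[\log\frac{\sigma_{n+m}}{d^m\sigma_n}\leq-1+(2m+2)\sum_{n\leq i<n+m}\xi_i.\]
If the sum vanishes, this is Lemma \ref{fine}. Otherwise the sum is at least $\log K\geq 1$, and the claim follows from Lemma \ref{crude}, since $\log(CK_i)\leq2\log K+\xi_i$. Adding over consecutive blocks and using Lemma \ref{rare}, we get
\[\limsup_n\frac1n\log\frac{\sigma_n}{d^n}\leq-\frac1m+CmK^{-1/2}.\]
This is negative for large $K$. Therefore $|g(x)|\leq C\sum d^{-n}\sigma_{n+1}<\infty$.
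\end{proof}

\begin{proof}[Proof of Lemma \ref{rare}]
Let $N$ be large. Take times $N\leq n_1<\dots<n_p<2N$ with gaps at least $\sqrt N$, and numbers $t_1,\dots,t_p\geq2$. We first show that the set $X$ of points with $K_{n_i}>t_i$ for all $i$ satisfies
\begin{equation}\label{product}
\mu(X)\leq\prod_i(C/t_i).
\end{equation}
For $x\in X$ and each $i$, choose a scale $\sigma$ at which the ratio defining $K_{n_i}$ exceeds $t_i/2$, and let $B_i(x)=B(x,e^{-\sigma})$. Since $\sigma_{n+1}\geq\beta\sigma_n$, we have $B_{i+1}(x)\subset B_i(x)$. For the same reason, $\sigma/4\geq\sigma_n$ for some $n\geq n_i-C\log N$.

For $i<p$, apply \eqref{mean} at this time $n$ to $u_*$ and $g$. It bounds $|v_{n_{i+1}}-g|[\sigma']$ by $C\theta^{n_{i+1}-n}d^{-n}\sigma$ for $\sigma'=\sigma/4$ and $\sigma'=\sigma/2$. By convexity,
\[\nu_{v_{n_{i+1}}}(\sigma/2)\leq\nu_g(\sigma/4)+C\theta^{\sqrt N}N^Cd^{-n_i}\leq\frac2{t_i}\,\nu_{v_{n_i}}(\sigma).\]
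The final bound also holds for $\nu_g(\sigma/2)$, for all $i\leq p$. Write $\mu^i=\mu_{v_{n_i}}$ and $\mu^{p+1}=\mu$. By \eqref{slope},
\begin{equation}\label{step}
\mu^{i+1}(5B_i(x))\leq(C/t_i)\,\mu^i(B_i(x)).
\end{equation}

We now show by descending induction on $i$ that every $X'\subset X$ has outer $\mu$-measure at most
\[\prod_{l\geq i}(C/t_l)\cdot\mu^i\Bigl(\bigcup_{x\in X'}B_i(x)\Bigr).\]
Vitali's covering lemma gives disjoint balls $B_i(x_\alpha)$ and a partition of $X'$ into sets $X'_\alpha$, with $B_i(x)\subset5B_i(x_\alpha)$ for $x\in X'_\alpha$. The outer measure of $X'_\alpha$ is at most $\prod_{l>i}(C/t_l)\,\mu^{i+1}(5B_i(x_\alpha))$. This is trivial for $i=p$, and follows from the induction hypothesis otherwise. Applying \eqref{step} and summing over $\alpha$ completes the induction. The case $i=1$ is \eqref{product}.

The first assertion of the lemma follows from the case $p=1$ and the Borel--Cantelli lemma. For the second, split $[N,2N)$ into residue classes modulo $\lceil\sqrt N\rceil$. We have
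\[e^{\xi_n/2}\leq1+\sum_{j\geq0}(2^{j+1}K)^{1/2}\,{\bf 1}_{\{K_n>2^jK\}}.\]
Multiply these inequalities over a class and use \eqref{product}. The integral of $\exp(\frac12\sum\xi_n)$ is then at most $(1+CK^{-1/2})^{\sqrt N+1}$. So the sum over the class is at most $6CK^{-1/2}\sqrt N$, outside a set of measure $\exp(-CK^{-1/2}\sqrt N)$. We conclude by Borel--Cantelli, over all classes and all $N$ that are powers of $2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{crude}]
By \eqref{point} and \eqref{mean}, $\sigma_{n+1}\leq C\tau_n$. So it is enough to bound $\tau_n$.

We begin by discarding the points of $\Crit$ near which $g$ is unusually negative. For integers $t\geq4s$ and a large constant $C_2$, put
\[E(s,t)=\{y\in\Crit:\ g^{t-1}(y)<-\chi(t)-C_2s\}.\]
For each component $W$, choose a maximal $e^{-t}$-separated subset $\{y_\alpha\}$ of $E(s,t)\cap W$. The sets $W\cap B(y_\alpha,e^{-t}/2)$ are disjoint, and each has area at least $ce^{-(2k-2)t}$ by Lelong's theorem. On them, $g^t<\sup_Wg^t-C_2s$. By (F4) on $W$, there are at most $Ce^{(2k-2)t-cC_2s}$ points $y_\alpha$.

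Suppose that $\lceil\sigma_n\rceil=s$ and $\dist(f^nx,E(s,t))\leq e^{-t}$. Then $x$ is within $2e^{s-t}$ of a preimage of some $y_\alpha$ at which $f^n$ is a local biholomorphism. Each $y_\alpha$ has at most $d^{kn}$ such preimages. By \eqref{slope}, these points $x$ have measure at most
\[Cd^{kn}e^{(2k-2)s-cC_2s}\leq e^{-s},\]
because $s\geq\beta^n$ and $C_2$ is large. This is summable over $n$, $s\geq\beta^n$ and $t\leq n^3s$. So for almost every $x$ and large $n$,
\begin{equation}\label{avoid}
\dist(f^nx,E(s,t))>e^{-t}\qquad(s=\lceil\sigma_n\rceil,\ 4s\leq t\leq n^3s).
\end{equation}

Now assume $\tau_n\geq50\sigma_n$. Put $\sigma=\min(\tau_n-2,n^3\sigma_n)$ and $t=\lfloor\sigma/2\rfloor$. There is a zero $x'$ of $J_F\circ F^n$ within $e^{-\sigma}/4$ of $x$. Since $\omega+\ddc v_n$ dominates $cd^{-n}$ times the divisor of $J_F\circ F^n$, Lelong's theorem and \eqref{slope} give
\[\nu_{v_n}(\sigma)\geq cd^{-n}.\]

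The point $y=f^n(x')\in\Crit$ is within $e^{-t}$ of $f^nx$, so $y\notin E(s,t)$ by \eqref{avoid}. The closed ball of radius $e^{1-t}$ about $y$ lies in $f^n(B(x,e^{-\sigma/4}))$. Hence the supremum of $g\circ f^n$ on $B(x,e^{-\sigma/4})$ is at least $-\chi(t)-C_2s$.

On $B(x,e^{-\sigma_n})$, the function $U=d^n(\hat g-\hat g_n(x))-1$ is psh and satisfies $g\circ f^n-2\leq U\leq0$. The submean inequality therefore gives $U[\sigma/4]\geq-C(\chi(t)+\sigma_n)$. By convexity and Lemma \ref{loja},
\[d^n\nu_g(\sigma/4)\leq\frac8\sigma\bigl(U[\sigma/8]-U[\sigma/4]\bigr)\leq C\bigl(\eps(\beta^n)+\sigma_n/\sigma\bigr).\]
It follows that $K_n\bigl(\eps(\beta^n)+n^{-10}+\sigma_n/\sigma\bigr)\geq c$. By Lemma \ref{rare}, for large $n$ this forces $\sigma\leq CK_n\sigma_n<n^3\sigma_n$. Hence $\tau_n=\sigma+2\leq CK_n\sigma_n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fine}]
Put $\sigma^*=K^{2m}\sigma_n$. By Lemma \ref{crude}, for $0\leq i<m$ we have $\sigma_{n+i}\leq K^{2i}\sigma_n$ and $\tau_{n+i}\leq\sigma^*$. For large $n$, the interval $[\sigma_n,\sigma^*]$ lies in the range of scales defining each $K_{n+i}$. Set
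\[V(s)=d^n(\hat g[s]-\hat g[\sigma^*]),\qquad\Theta=\sigma_n+|u_*\circ f^n|[\sigma^*]<\infty.\]

We have $|u_*\circ f^{n+i}|=d^{n+i}(\hat g_{n+i}-\hat v_{n+i})$, and $\hat g_{n+i}[\sigma]$ is non-increasing in $\sigma$. Integrate the inequality $K_{n+i}\leq K$ between $s$ and $\sigma^*$, and use \eqref{mean} at the scale $s$. For large $n$ this gives
\begin{equation}\label{first}
|u_*\circ f^{n+i}|[\sigma^*]\leq C(\theta d)^is+4Kd^iV(s/4)+\sigma_n\qquad(\sigma_n\leq s\leq\sigma^*).
\end{equation}

Next let $l<m$. Choose $m'>m$, depending only on $K$, with $\theta^{m'}K^{2m}\leq\theta^m$. Lemma \ref{psef} and \eqref{mean} give respectively
\begin{gather*}
d^n(g_{n+l}-g_{n+m'})\leq C\theta^l|u_*\circ f^n|+\sum_{i<m'}C_i,\\
d^n(g_{n+m'}-g)[\sigma^*]\leq C\theta^{m'}\sigma^*\leq C\theta^l\sigma_n,
\end{gather*}
where the $C_i$ are the constants of Lemma \ref{psef}. Their sum is at most $\theta^l\sigma_n$ for large $n$. Since $g\leq g_{n+l}$, and $\hat g_{n+l}$ oscillates by at most $d^{-n-l}$ on $B(x,e^{-\sigma_{n+l}})$, we deduce that $V(\sigma_{n+l})\leq C\theta^l\Theta$. Taking $s=4\sigma_{n+l}$ in \eqref{first}, we obtain
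\begin{equation}\label{loop}
|u_*\circ f^{n+i}|[\sigma^*]\leq Cd^i\bigl(\theta^iK^{2l}\sigma_n+K\theta^l\Theta\bigr)\qquad(0\leq i,l<m).
\end{equation}

We use \eqref{loop} twice. First take $i=0$ and $l=l_1=\lceil(\log K)^2\rceil$. Then $CK\theta^{l_1}\leq1/2$, so $\Theta\leq CK^{2l_1}\sigma_n$. Then take $l=l_2=\lceil(\log K)^4\rceil$. By \eqref{point} and $|u_J|\leq2|u_*|$,
\[a(f^{n+i}x)\leq Cd^i\bigl(\theta^iK^{2l_2}+\theta^{l_2}K^{2l_1+1}\bigr)\sigma_n\qquad(0\leq i<m).\]
As $\beta<\theta d$, the recursion defining $\sigma_{n+m}$ gives
\[\sigma_{n+m}\leq Cd^m\bigl(\theta^mK^{2l_2}+\theta^{l_2}K^{2l_1+1}\bigr)\sigma_n.\]
The bracket tends to $0$ as $K\to\infty$.
\end{proof}

\section{The criterion and its consequences}

\begin{proof}[Proof of the theorem]
If \eqref{series} diverges, $T_f$ is pluripolar by Proposition \ref{diverge}. Then $F$ is not exceptional, by Lemma \ref{nonexc}. Since $\Lambda^nu-g=d^{-n}(u-g)\circ f^n$, Proposition \ref{volume} gives $\|\Lambda^nu-g\|_{L^1}\leq C\theta^n$ for all normalized $u$. This is the asserted convergence.

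Suppose now that \eqref{series} converges. If $T_f$ were pluripolar, $F$ would not be exceptional, and Proposition \ref{converge} would contradict (F3). By Lemma \ref{zeroone}, $T_f$ gives no mass to pluripolar sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Being an infimum over an open ball, $\lambda_F(r)$ is upper semicontinuous in $F$. So the sum \eqref{series} is lower semicontinuous, and is infinite on a $G_\delta$ set. It is infinite when $\lambda(f)<d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
If $\delta_n(H)<1$, then $\bar\kappa_n\geq d^{-n}$ by \eqref{count1}, so $\eta(H)\geq cd^{-n}$ by Proposition \ref{unstable}(a). If $\delta_n(H)=1$, Proposition \ref{unstable}(b) gives $\eta(H)\leq C\vartheta^n$ for some $\vartheta=\vartheta(k,d)<1$. Since $(\rho_n)$ is non-increasing, it follows that
\[c\sum_{n:\ \rho_n<r}d^{-n}\leq\eta_F(r)\leq C\sum_{n:\ \rho_n<r}\vartheta^n.\]
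The number of $j\geq1$ with $\rho_n<e^{-2^j}$ is $\ell_n/\log2+O(1)$. Summing over $r=e^{-2^j}$ gives both implications.

The condition $\deg h^n<d^n$ means that, on every line, the resultant of $\sum s^i(H^n)_i$ and $\sum t^i(H^n)_i$ vanishes for all $s$ and $t$. It is thus defined by integer polynomials in $H$ of degree and logarithmic height at most $C^n$. If $f$ is stable, one of them is nonzero at $F$. If moreover $F$ has algebraic coefficients, Liouville's inequality bounds its modulus at $F$ from below by $\exp(-C^n)$. As this polynomial is $\exp(C^n)$-Lipschitz near $F$, we get $\rho_n\geq\exp(-C^n)$ for a larger $C$. Hence $\ell_n=O(n)$, and \eqref{series} converges.
\end{proof}

\end{document}
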